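\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{qu}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\Elog}{E_{\log}}
\newcommand{\fr}{\mathfrak r}

\begin{document}

\title{Viscous Selection of the Kelvin--Hicks Constant for Arbitrary Thin Vortex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant term in the Kelvin--Hicks formula depends on the vorticity profile of the core. We prove that viscosity erases this dependence. We consider the axisymmetric Navier--Stokes equations without swirl, with nonnegative initial vorticity of circulation $\Gamma$, ring radius $R$ and core size $\e_0R$. The initial core may have any shape, and no relation between $\e_0$ and the viscosity $\nu\le\Gamma$ is assumed. The ring stays concentrated until a fixed fraction of the diffusive time $R^2/\nu$. With $\e=\sqrt{4\nu t}/R$, in the regime $1\ll|\log\e|\ll|\log\e_0|$ its core is close to a Gaussian and its speed is
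\[
\frac{\Gamma}{4\pi R}\Big(\log\frac{8R}{\sqrt{4\nu t}}-\frac{1+\log2-\gamma_E}{2}+o(1)\Big),
\]
uniformly in the initial data and in the Reynolds number. The proof uses a Lyapunov functional built from the energy and the $L^p$ Casimirs with $1<p\le2$. Its decay follows from the logarithmic Sobolev inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kelvin--Hicks formula}
A thin vortex ring of circulation $\Gamma$, radius $R$ and core radius $a$ moves along its axis with speed
\begin{equation}\label{eq:KH}
W=\frac{\Gamma}{4\pi R}\Big(\log\frac{8R}{a}-\kappa_0+o(1)\Big)\qquad\text{as }a/R\to0 .
\end{equation}
In an ideal fluid the constant $\kappa_0$ is not universal. It equals $1/4$ for a uniform core, and other steady cores give other values \cite{Fra70}. Abe and Woo \cite{AW} asked whether the core can be selected rather than prescribed. They maximized the energy under constraints on the impulse and on one $L^p$ Casimir. As $p\to1^+$, their cores converge to an optimizer of the logarithmic Hardy--Littlewood--Sobolev inequality, and $\kappa_0=1$ for their choice of $a$.

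In a viscous fluid one expects the dynamics to make the selection. Following Tung and Ting \cite{TT}, Saffman \cite{Saf70} took a Gaussian core of radius $a=\sqrt{4\nu t}$ and found
\begin{equation}\label{eq:Saffman}
W_S(t)=\frac{\Gamma}{4\pi R}\Big(\log\frac{8R}{\sqrt{4\nu t}}-\frac{1+\log2-\gamma_E}{2}\Big),
\end{equation}
where $\gamma_E$ is Euler's constant, so that $\kappa_0\approx0.558$. Gallay and \v Sver\'ak \cite{GS24b} justified \eqref{eq:Saffman} for the solution that starts from an exact circular filament. This solution is Gaussian from the start. A general ring is not. At high Reynolds number it can travel arbitrarily far, deform and shed vorticity before viscosity acts on its core.

\begin{qu}\label{q:1}
Does every thin vortex ring forget its initial core and move with the speed \eqref{eq:Saffman}, however small the viscosity is?
\end{qu}

We answer this question affirmatively for nonnegative axisymmetric vorticity.

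\subsection{Energy--Casimir principle}
We write $X=(z,r)$ and $Y=(z',r')$ for points of the half-plane $\Pi=\{r>0\}$. Let $\omega$ be the azimuthal vorticity of an axisymmetric flow without swirl, and let $\zeta=\omega/r$. The Navier--Stokes equations read
\begin{equation}\label{eq:NS}
\zeta_t+u\cdot\nabla\zeta=\nu\Big(\Delta_{z,r}+\frac3r\partial_r\Big)\zeta,\qquad
u=\frac1r(\partial_r\psi,-\partial_z\psi),\qquad
\psi=\frac1{2\pi}\int_\Pi\cG(X,Y)\omega(Y)\,dY,
\end{equation}
where
\[
\cG=\sqrt{rr'}\,F(d^2),\qquad d=d(X,Y)=\frac{|X-Y|}{\sqrt{rr'}},\qquad
F(s)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2(1-\cos\theta)+s}} .
\]
The kinetic energy is $E[\omega]=\frac12\iint\cG\,\omega(X)\omega(Y)\,dX\,dY$. For initial data $\omega_0\ge0$ we define the circulation and the ring radius by
\[
\Gamma=\int_\Pi\omega_0\,dX,\qquad \Gamma R^2=\int_\Pi r^2\omega_0\,dX .
\]
We describe a thin ring through one Casimir and the energy. Given $A>0$ and $\e_0\in(0,1)$, we assume that $\omega_0$ has bounded support and
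\begin{equation}\label{eq:data}
0\le\frac{\omega_0}{r}\le\frac{\Gamma}{\pi R^3\e_0^2},\qquad
E[\omega_0]\ge\frac{\Gamma^2R}{2}\Big(\log\frac1{\e_0}-A\Big).
\end{equation}
The number $A$ may be large. For example, let $\varphi\ge0$ be any bounded, compactly supported function with unit integral, and let $X_0\in\Pi$. For small $a$, the vorticity $\Gamma a^{-2}\varphi((X-X_0)/a)$ satisfies \eqref{eq:data} with $\e_0$ comparable to $a/R$ and with $A$ depending only on $\varphi$. No symmetry, monotonicity or connectedness of $\varphi$ is needed. The core size at time $t$ is measured by
\[
\e(t)=\max\{\e_0,\sqrt{4\nu t}/R\}.
\]

\subsection{Main results}

\subsubsection{Persistence of the ring}
The first result shows that the ring survives on the diffusive time scale.

\begin{theorem}[Concentration and leading-order speed]\label{t:1}
For every $A>0$ there exist $\e_*\in(0,1)$ and $C>0$ with the following property. Let $0<\nu\le\Gamma$, let $\omega_0$ satisfy \eqref{eq:data} with $\e_0<\e_*$, and set $T_*=\e_*^2R^2/(4\nu)$. Then there exist points $X_c(t)\in\Pi$ and a function $Z\in C[0,T_*]\cap C^1(0,T_*]$ such that, for $0<t\le T_*$ and $\e=\e(t)$,
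\begin{gather}
\int_{|X-X_c|>\Lambda\e R}\Big(1+\frac{r^2}{R^2}\Big)\omega\,dX\le\frac{C\Gamma}{\log\Lambda}\qquad(2\le\Lambda\le1/\e),\label{eq:t1a}\\
|X_c-(Z,R)|\le\frac{CR}{|\log\e|},\qquad
\Big|\dot Z-\frac{\Gamma}{4\pi R}\log\frac1\e\Big|\le\frac{C\Gamma}{R}.\label{eq:t1b}
\end{gather}
\end{theorem}

\subsubsection{Selection of the core and of the constant}
We measure the distance to the Gaussian rings by
\[
\operatorname{dist}(t)=\inf_{X_*\in\Pi}\int_\Pi\Big|\frac{\omega(X,t)}{\Gamma}-\frac1{\pi\e^2R^2}\exp\Big(-\frac{|X-X_*|^2}{\e^2R^2}\Big)\Big|\,dX,\qquad\e=\e(t).
\]

\begin{theorem}[Viscous selection]\label{t:2}
For every $A>0$ and $\eta>0$ there exists $\theta\in(0,\e_*)$ such that the following statements hold for every $\nu$ and $\omega_0$ as in Theorem \ref{t:1}.

\noindent(i) (Gaussian core and Saffman's speed). At every time with $\e_0^{\theta}\le\e(t)\le\theta$,
\[
\operatorname{dist}(t)\le\eta,\qquad|\dot Z(t)-W_S(t)|\le\eta\,\frac\Gamma R .
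\]

\noindent(ii) (Early times). The set $\mathcal B$ of all times with $\e_0<\e(t)\le\theta$ and $\operatorname{dist}(t)>\eta$ satisfies $\int_{\mathcal B}dt/t\le1/\theta$.
\end{theorem}

\begin{corollary}[Distance traveled]\label{c:3}
As $\e(t)\to0$ and $\log\e(t)/\log\e_0\to0$,
\[
Z(t)-Z(0)=\frac{\Gamma t}{4\pi R}\Big(\log\frac{8R}{\sqrt{4\nu t}}-\frac{\log2-\gamma_E}2+o(1)\Big),
\]
uniformly in $\nu\le\Gamma$ and in $\omega_0$ satisfying \eqref{eq:data} with fixed $A$.
\end{corollary}

\begin{remark}[Uniformity]
The constants do not depend on the Reynolds number $\mathrm{Re}=\Gamma/\nu$. For instance, $\mathrm{Re}$ may be exponentially large in $1/\e_0$. In units of the advection time $R^2/\Gamma$, the results cover times of order $\mathrm{Re}$.
\end{remark}

\begin{remark}[Limitations]
The proof uses compactness and gives no explicit dependence of $\theta$ on $\eta$. The constant $\kappa_0$ is identified only once $\e\ge\e_0^\theta$. The reason is that \eqref{eq:data} does not prevent the ring from shedding a fraction of order $1/|\log\e_0|$ of its circulation, which would change the speed by an amount of order $(\Gamma/R)\log\e/\log\e_0$.
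\end{remark}

\subsection{Comparison with previous work}
For the Euler equations, Benedetto, Caglioti and Marchioro \cite{BCM} used the energy to show that a thin ring stays concentrated. Guo, Jeong and Zhao \cite{GJZ} treated essentially the class \eqref{eq:data}. They proved the Kelvin--Hicks law for all time with an $O(1)$ error in the speed, and observed that this error cannot be removed in that class. Theorem \ref{t:1} is a viscous counterpart of their result. Theorem \ref{t:2} shows that viscosity removes the $O(1)$ uncertainty.

For the Navier--Stokes equations with general concentrated data, Brunelli and Marchioro \cite{BM} obtained the leading-order speed for times of order $1/|\log\e_0|$, in a regime where diffusion is a perturbation. The theorem of Gallay and \v Sver\'ak \cite{GS24b} concerns filament data and times up to $\mathrm{Re}^\sigma R^2/\Gamma$ with a small $\sigma>0$. In that setting it is far more precise than ours. They conjectured that the approximation persists for exponents close to $1$. Our results reach the exponent $1$, for data that need not be close to any particular profile.

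In the plane, Gallay and Wayne \cite{GW} proved that the Lamb--Oseen vortex attracts every solution with integrable vorticity. Theorem \ref{t:2} is an analogue for rings. The relative entropy used in \cite{GW} involves the second moment of the vorticity. For a ring this moment is not controlled, because shed vorticity is left far behind.

\subsection{Ideas of the proof}
Let $\Gamma=R=1$ and $L=\log(1/\e)$. We use only the energy, the impulse and the Casimirs, whose balance laws contain no contribution from advection. This is why the Reynolds number does not enter.

\subsubsection{The Lyapunov functional}
Up to truncations, we study
\[
\cH=L-2E+\int_1^2\Big((\pi\e^2)^{p-1}\int_\Pi\zeta^pr\,dX\Big)\frac{dp}{p(p-1)}+\text{const}.
\]
Thus no Casimir exponent is singled out. The planar version of $\cH$ is Arnold's free energy for the Gaussian vortex, whose second variation was used in \cite{GS24a,GS24b}. We need it far from the Gaussian. Writing the Casimir as a superposition of powers lets us apply the logarithmic Sobolev inequality for each $p$, in the spirit of Carlen and Loss \cite{CL}.

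\subsubsection{The wake}
A bound $\cH\le C$ allows a circulation $\mu\sim1/L$ outside the core. This produces terms of size $1/L$ in $d\cH/d\tau$, where $\tau=\log\e^2$. Since $\tau$ ranges over an interval of length about $2|\log\e_0|$, the sign of these terms is decisive. Removing circulation $\mu$ from the core gains $3\mu/4$. The removed vorticity may sit near the axis, where its Casimirs hardly decay, and this costs at most about $\mu\log2$. The proof works because $\log2<3/4$. It gives
\[
\frac{d\cH}{d\tau}\le-\frac{c\,\cH-o(1)}{L},\qquad\text{hence}\qquad\cH\le C\Big(\frac{\log\e}{\log\e_0}\Big)^{2c}+o(1).
\]

\subsubsection{The peak}
To obtain the constant $\log 2$ we must truncate the Casimir just above the maximum of the Gaussian. We show that little vorticity exceeds this level. For this we adapt parabolic symmetrization \cite{Ban}, which was applied to planar vorticity in \cite{GGL}.

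\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{s:2} we prove two planar inequalities.
\item In \S\ref{s:3} we define $\cH$ and show that it controls the core.
\item In \S\ref{s:4} we bound the peak of the vorticity.
\item In \S\ref{s:5} we estimate the dissipation of $\cH$.
\item In \S\ref{s:6} we compute the speed and prove the main results.
\end{itemize}

\section{Planar inequalities}\label{s:2}

On $\R^2$ we use the measure $dm_0=dy/\pi$ and the Gaussian $G(y)=e^{-|y|^2}$. For $g\ge0$ we set
\begin{gather*}
N_p[g]=\int g^p\,dm_0,\qquad J_p[g]=\frac1{p^2}\int|\nabla g^{p/2}|^2\,dm_0,\\
\Elog[g]=\iint\log\frac1{|y-y'|}\,g(y)g(y')\,dm_0(y)\,dm_0(y').
\end{gather*}
Then $N_p[G]=1/p$, $J_p[G]=1/p^2$ and $\Elog[G]=(\gamma_E-\log2)/2$.

We use the Euclidean logarithmic Sobolev inequality \cite{Wei,Car}. Every probability density $\varrho$ on $\R^2$ with finite entropy satisfies
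\begin{equation}\label{eq:LSI}
\int|\nabla\sqrt\varrho|^2\,dy\ge\pi e\exp\Big(\int\varrho\log\varrho\,dy\Big),
\end{equation}
with equality only for translates of radial Gaussians.

\subsection{Dissipation inequality}

\begin{lemma}\label{l:planar}
Let $g\in L^1\cap L^\infty(\R^2)$ be nonnegative.

\noindent(i) If $g\le2$, $1/2\le N_1\le2$ and $1<p_0<2$, then, with an absolute constant $C$,
\[
\int_{p_0}^2\Big(J_p-\frac{N_p}p\Big)dp\ge N_2-\frac12+(1-N_1)-C(1-N_1)^2-C(p_0-1).
\]

\noindent(ii) If $N_1=1$, then
\[
\cV_0[g]:=\int_1^2\Big(J_p-\frac{N_p}p\Big)dp-N_2+\frac12\ge0,
\]
with equality only if $g$ is a translate of $G$.
\end{lemma}

\begin{proof}
Let $n(p)=\log(pN_p)$. Applying \eqref{eq:LSI} to $g^p/(\pi N_p)$ gives $p^2J_p\ge e^{pn'}$. We set
\[
b(p)=1-\log\frac2p\in(0,1],\qquad v=\frac nb,\qquad V(p)=\frac bp(e^v-1).
\]
Since $b'=1/p$, we have $p^2V'=(1-b)(e^v-1)+e^v(pn'-v)$. Since $pN_p=e^{bv}$, it follows that
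\begin{equation}\label{eq:calib}
p^2\Big(J_p-\frac{N_p}p-V'\Big)\ge\big[e^{pn'}-e^v-e^v(pn'-v)\big]+\big[be^v+1-b-e^{bv}\big].
\end{equation}
Both brackets are nonnegative by convexity of the exponential. As $V(2)=N_2-1/2$, we obtain
\[
\int_{p_0}^2\Big(J_p-\frac{N_p}p\Big)dp\ge N_2-\frac12-V(p_0).
\]
In case (i), the bound $N_{p_0}\le2^{p_0-1}N_1$ gives $V(p_0)\le b(1)(N_1^{1/b(1)}-1)+C(p_0-1)$. A Taylor expansion at $N_1=1$ proves (i).

In case (ii), $V(p_0)\to0$ as $p_0\to1$, so $\cV_0\ge0$. If $\cV_0=0$, then for almost every $p$ equality holds in \eqref{eq:LSI} and the second bracket in \eqref{eq:calib} vanishes. Hence $g$ is a Gaussian with $N_p=1/p$ for all $p$, that is, a translate of $G$.
\end{proof}

\subsection{Free energy}

\begin{lemma}\label{l:free}
Let $g\in L^\infty(\R^2)$ satisfy $g\ge0$, $N_1=1$ and $\int g\log(2+|y|)\,dy<\infty$. Then
\[
\cH_0[g]:=\Elog[G]-\Elog[g]+\int_1^2\Big(N_p-\frac1p\Big)\frac{dp}{p(p-1)}\ge0,
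\]
with equality only if $g$ is a translate of $G$.
\end{lemma}

\begin{proof}
Let $g_\tau$ solve $\partial_\tau g=\frac14\Delta g+\frac12\nabla\cdot(yg)$ with initial value $g$. It is the density of $e^{-\tau/2}Y_0+(1-e^{-\tau})^{1/2}Y_1$, where $Y_0$ and $Y_1$ are independent with densities $g$ and $G$. Thus $g_\tau$ is uniformly bounded and is continuous in $L^1$ on $[0,\infty]$, with $g_\infty=G$. Moreover, $g_\tau\log(2+|y|)$ is uniformly integrable.

In particular $\int g_\tau|\log g_\tau|\,dy$ is bounded, so $|N_p[g_\tau]-1|\le C(p-1)$. Hence $\cH_0[g_\tau]$ is continuous on $[0,\infty]$ and vanishes at $\tau=\infty$. For $\tau>0$,
\[
\frac{d}{d\tau}N_p=(p-1)(N_p-pJ_p),\qquad\frac d{d\tau}\Elog=\frac12-N_2 .
\]
Therefore $\cH_0[g]=\int_0^\infty\cV_0[g_\tau]\,d\tau$, and Lemma \ref{l:planar}(ii) gives $\cH_0[g]\ge0$. If $\cH_0[g]=0$, then $g_\tau$ is a translate of $G$ for almost every $\tau$. Letting $\tau\to0$, so is $g$.
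\end{proof}

\section{The energy--Casimir functional}\label{s:3}

By scaling space and time, we assume from now on that $\Gamma=R=1$ and $\nu\le1$. In this section we define the Lyapunov functional and show that an upper bound for it confines the vorticity to a core of size $\e$.

\subsection{Known facts}For our data, \eqref{eq:NS} has a unique global solution with $\omega\in C([0,\infty);L^1(\Pi))$ \cite[Theorem 1.1]{GS15}. For $t>0$, $\zeta$ is positive, smooth on $\R^3$ and rapidly decaying. It satisfies
\begin{gather}
\int\omega\,dX\le1,\qquad\int r^2\omega\,dX=1,\qquad 2\dot E=-4\pi\nu\int\zeta^2r^3\,dX,\label{eq:laws}\\
\|\zeta(t)\|_\infty\le\min\{\|\zeta_0\|_\infty,\ C(\nu t)^{-3/2}\},\label{eq:Nash}
\end{gather}
where $C$ is an absolute constant; see \cite{FS,GS15}. For a convex $\Phi\ge0$ with $\Phi(0)=0$, integration by parts gives
\begin{equation}\label{eq:cas}
\frac d{dt}\int\Phi(\zeta)r\,dX\le-\nu\int\Phi''(\zeta)|\nabla\zeta|^2r\,dX,
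\end{equation}
because the boundary term on the axis is $-2\nu\int\Phi(\zeta(z,0))\,dz\le0$. Differential inequalities in time are understood in integrated form.

The function $F$ is positive and decreasing, and as $s\to0$,
\begin{equation}\label{eq:F}
F(s)=\log\frac8{\sqrt s}-2+O(s|\log s|),\qquad sF'(s)=-\frac12+O(s|\log s|).
\end{equation}
The kernel $K$ in $u=\int K(X,Y)\omega(Y)\,dY$ satisfies $|K|\lesssim|X-Y|^{-1}$. For these facts see \cite[\S2]{GS15}. We also recall that $2\operatorname{arcsinh}(d/2)$ is the hyperbolic distance on $\Pi$.

\subsection{Definition of the functional}
A \emph{state} is a pair $(\omega,\e)$, where $\e>0$ is small, $\zeta=\omega/r$ is nonnegative and bounded, $\int\omega\le1$ and $\int r^2\omega=1$. We set
\[
L=\log\frac1\e,\qquad f=\pi\e^2\zeta,\qquad dm=\frac{r\,dX}{\pi\e^2},\qquad p_0=1+L^{-2},\qquad\lambda_*=\frac{21}{20}.
\]
Note that $f\,dm=\omega\,dX$. Let $\phi_p(\lambda)=\lambda^p$ for $\lambda\le\lambda_*$, continued for $\lambda>\lambda_*$ by its tangent line. We define the convex increasing function
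\[
\Phi(\lambda)=\int_{p_0}^2\frac{\phi_p(\lambda)}{p(p-1)}\,dp+\frac12\Big(\lambda\log\frac\lambda{\lambda_*}-\lambda+\lambda_*\Big)\mathbf 1_{\{\lambda>\lambda_*\}} .
\]
Then
\[
h(\lambda):=\lambda\Phi''(\lambda)=\begin{cases}\int_{p_0}^2\lambda^{p-1}dp,&\lambda<\lambda_*,\\ 1/2,&\lambda>\lambda_*,\end{cases}
\qquad S(\lambda):=\lambda\Phi'(\lambda)-\Phi(\lambda)=\int_0^\lambda h .
\]
Since $\lambda_*\log2<0.73$,
\begin{equation}\label{eq:S}
S(\lambda)\le\beta\lambda\quad\text{for all }\lambda\ge0,\qquad\beta:=0.73<\frac34 .
\end{equation}
The functional is $\cH=D+\cC$, where
\[
D=L+\log8-2+\Elog[G]-2E,\qquad\cC=\int\Phi(f)\,dm-\int_{p_0}^2\frac{dp}{p^2(p-1)} .
\]

By \eqref{eq:data} and \eqref{eq:Nash}, the states $(\omega(t),\e(t))$ satisfy $f\le C_0/\e$ with an absolute constant $C_0\ge1$. Given $A_1,M\ge1$, we call a state \emph{admissible} if
\begin{equation}\label{eq:adm}
f\le\frac{C_0}\e,\qquad\int(f-1)_+\,dm\le\frac ML,\qquad\cH\le A_1 .
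\end{equation}
We always assume that $\e$ is small in terms of $A_1$ and $M$. We write $f_1=\min\{f,1\}$, and we split $\omega=\omega_1+\omega_2$ with $\omega_1\,dX=f_1\,dm$.

\subsection{Concentration}
Let $\sigma=\sqrt r\,\omega$ and $|\sigma|=\int\sigma\,dX$, so that $2E=\iint F(d^2)\sigma\sigma$. The function $q(r)=r^2/4+3/4-\sqrt r$ is nonnegative, and
\begin{equation}\label{eq:q}
1-|\sigma|=\int q\,\omega\,dX+\frac34\Big(1-\int\omega\,dX\Big),\qquad1+r^2\lesssim\sqrt r+q(r).
\end{equation}

\begin{lemma}[Short-range interaction]\label{l:short}
For an admissible state,
\begin{gather}
\int\log_+\frac\e d\ \omega(Y)\,dY\lesssim M(1+\log_+r),\qquad\iint\log_+\frac\e d\ \sigma\sigma\lesssim1,\label{eq:short}\\
\int\cG(X,Y)\omega(Y)\,dY\lesssim L(1+r^2),\label{eq:psi}
\end{gather}
with absolute constants.
\end{lemma}

\begin{proof}
Consider a part $\tilde\omega$ of $\omega$ with mass $a_1$ and with $\tilde f\le a_\infty$, where $a_\infty\ge1$. We have $r'\simeq r$ when $d\le\e$. Hence, for every $\Lambda\ge1$,
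\[
\int\log_+\frac\e d\ \tilde\omega(Y)\,dY\le a_1\log\Lambda+\int\log_+\frac\e{\Lambda d}\ \tilde\omega(Y)\,dY\le a_1\log\Lambda+\frac{Ca_\infty r^3}{\Lambda^2}.
\]
We take $\Lambda^2=a_\infty\max\{r,1\}^3$. This gives the bound $C(1+\log_+r)$ for $\omega_1$, and $CM(1+\log_+r)$ for $\omega_2$. Consequently,
\[
\iint\log_+\frac\e d\ \sigma\sigma\lesssim\int(1+r^{3/2})(\omega+M\omega_2)\,dX\lesssim1+M(M/L)^{1/4}\lesssim1,
\]
by H\"older's inequality. Finally, \eqref{eq:psi} follows from $F(d^2)\le L+C+\log_+(\e/d)$.
\end{proof}

For a point $X_c=(z_c,r_c)$ we introduce the quantities
\begin{gather*}
Q=1-|\sigma|+\iint_{d>\sqrt\e}\sigma\sigma,\\
\delta=\int\min\{|X-X_c|,1\}(1+r^2)\omega\,dX+|r_c-1|+1-\int\omega\,dX .
\end{gather*}

\begin{proposition}[Concentration]\label{p:conc}
For every admissible state there exists $X_c\in\Pi$ such that
\begin{gather}
|D|+|\cH|\le C,\qquad\delta\le C(Q+\sqrt\e)\le\frac CL,\label{eq:c1}\\
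\int\log_+\frac{\min\{|X-X_c|,1\}}\e\,\sigma\,dX\le C,\qquad
\int_{|X-X_c|>\Lambda\e}(1+r^2)\omega\,dX\le\frac C{\log\Lambda},\label{eq:c2}\\
1-\int f_1^p\,dm\le C\sqrt{p-1}+\frac{2M}L,\label{eq:c3}
\end{gather}
for $2\le\Lambda\le1/\e$ and $p_0\le p\le2$. The constant $C$ depends on $A_1$ but not on $M$.
\end{proposition}

\begin{proof}
Let $\ell(d)=\log_+(\min\{d,1\}/\e)$ and $T=L(1-|\sigma|)+\iint\ell(d)\sigma\sigma$. By \eqref{eq:F},
\[
F(d^2)\le L+C+\log_+\frac\e d-\ell(d).
\]
Together with \eqref{eq:short}, this gives $T\le D+C$. Since $\cC\ge-2\log L$, we have $T\le C+2\log L$. In particular, $Q\le2T/L$ is small.

We choose $X_c$ with $\int\ell(d(X,X_c))\sigma\,dX\le2T$. The set $\{d(\cdot,X_c)\le\sqrt\e\}$ then has $\sigma$-mass at least $1/2$. By the triangle inequality, the complement of $U=\{d(\cdot,X_c)\le3\sqrt\e\}$ has $\sigma$-mass at most $2Q$. On $U$ we have $r=r_c(1+O(\sqrt\e))$. Hence
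\[
1-3Q\le\int_U\sigma\,dX\le(1+C\sqrt\e)\sqrt{r_c}\,\min\{1,r_c^{-2}\},
\]
and so $|r_c-1|\lesssim Q+\sqrt\e$. With \eqref{eq:q} we obtain $\delta\lesssim Q+\sqrt\e$. We also obtain \eqref{eq:c2} with the constant $C(T+1)$.

Let $B$ be the disc of center $X_c$ and radius $\Lambda\e$, where $\Lambda=\exp((p-1)^{-1/2})\le1/\e$. Then $m(B)\le C\Lambda^2$, and H\"older's inequality gives
\[
\int f_1^p\,dm\ge(C\Lambda^2)^{1-p}\Big(\int_Bf_1\,dm\Big)^p\ge1-C(T+1)\sqrt{p-1}-\frac{2M}L .
\]
Since $\Phi(f)\ge\Phi(f_1)$, for every fixed $p_1\in(1,2)$ it follows that
\begin{equation}\label{eq:Clow}
\cC\ge\int_{p_1}^2\Big(\int f_1^p\,dm-\frac1p\Big)\frac{dp}{p(p-1)}-C(T+1)\sqrt{p_1-1}-\frac{CM\log L}L .
\end{equation}
Taking $p_1$ close to $1$ gives $\cC\ge-T/2-C$. Therefore $T\le\cH-\cC+C\le A_1+T/2+C$, and $T\le C$. All the assertions follow.
\end{proof}

We now use the variable $y=(X-X_c)/\e$. Then $dm=r\,dm_0$ with $r=r_c+\e y_2$, and we regard $f$ as a function of $y$. For a state, $\operatorname{dist}$ is defined as in the introduction. In statements about sequences of states we omit the index.

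\subsection{States with small free energy}

\begin{proposition}\label{p:small}
Consider a sequence of admissible states with $\e\to0$ and $\limsup\cH\le0$. Then $D\to0$, $L\delta\to0$ and $\operatorname{dist}\to0$.
\end{proposition}

\begin{proof}
It suffices to argue along a subsequence. Let $f_1$ converge weakly-$*$ to $f_\infty$. By \eqref{eq:adm}, \eqref{eq:c1} and \eqref{eq:c2}, we have $0\le f_\infty\le1$, $N_1[f_\infty]=1$ and $\int f_\infty\log(2+|y|)\,dy<\infty$.

Fix $\Lambda\ge1$. By \eqref{eq:F} and the monotonicity of $F$, uniformly in $d$,
\[
F(d^2)\le\log\frac8{\Lambda\e}-2+\log_+\frac{\Lambda\e}d-\frac L3\mathbf 1_{\{d>\sqrt\e\}}+o(1).
\]
Moreover,
\[
\iint\log_+\frac{\Lambda\e}d\ \sigma\sigma\longrightarrow\iint\log_+\frac\Lambda{|y-y'|}\,f_\infty f_\infty\,dm_0\,dm_0 .
\]
Indeed, the contribution of $f_1$ on a fixed disc $\{|y|\le\Lambda'\}$ converges by weak-$*$ convergence. By \eqref{eq:short} and \eqref{eq:c2}, the rest is at most $C(\Lambda,M)/\log\Lambda'+o(1)$. Letting $\Lambda\to\infty$, we obtain
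\[
\liminf\Big(D-\frac{LQ}3\Big)\ge\Elog[G]-\Elog[f_\infty].
\]
By \eqref{eq:Clow}, weak lower semicontinuity and Fatou's lemma, and then letting $p_1\to1$,
\[
\liminf\cC\ge\int_1^2\Big(N_p[f_\infty]-\frac1p\Big)\frac{dp}{p(p-1)} .
\]
Adding these inequalities gives $\cH_0[f_\infty]+\frac13\limsup LQ\le0$. By Lemma \ref{l:free}, $f_\infty$ is a translate of $G$ and $LQ\to0$. Hence $L\delta\to0$ by \eqref{eq:c1}. The two lower bounds are now zero, so $D\to0$ and $\cC\to0$.

Using \eqref{eq:Clow} once more, with $p_1\to1$, we find
\[
\int_{3/2}^2\Big(\int f_1^p\,dm-\frac1p\Big)\frac{dp}{p(p-1)}\longrightarrow0 .
\]
The function $\lambda\mapsto\int_{3/2}^2\lambda^p\,dp/(p(p-1))$ is uniformly convex on $[0,1]$. Thus $f_1\to f_\infty$ in $L^2_{\rm loc}$. With \eqref{eq:adm} and \eqref{eq:c2}, this gives $\operatorname{dist}\to0$.
\end{proof}

\section{The peak of the vorticity}\label{s:4}

We show that the second condition in \eqref{eq:adm} improves itself along the flow. For $U\subset\Pi$ we write $V(U)=\int_Ur\,dX$ and $P(U)=\int_{\partial U}r\,d\mathcal H^1$.

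\begin{lemma}[Isoperimetric inequality]\label{l:iso}
For an admissible state, let $B$ be the disc of center $X_c$ and radius $\sqrt\e$. Every bounded set $U\subset\Pi$ with piecewise smooth boundary satisfies
\[
P(U)^2\ge4\pi V(U)-e(U),\qquad e(U):=C\big(V(U)/L+V(U\setminus B)\big),
\]
where $C$ depends only on $A_1$.
\end{lemma}

\begin{proof}
If $V(U)>10\e$, then $V(U\setminus B)\ge V(U)/2$ and there is nothing to prove. Otherwise, let $\chi$ be a cutoff function equal to $1$ on $B$, supported in $\{|X-X_c|\le1/L\}$, with $|\nabla\chi|\lesssim L$. On its support $r=1+O(1/L)$. The sharp planar Sobolev inequality $\sqrt{4\pi}\|w\|_{L^2}\le\int|\nabla w|$, applied to $w=\chi\mathbf 1_U$, gives
\[
\sqrt{4\pi V(U\cap B)}\le(1+C/L)P(U)+CL\,V(U).
\]
Since $L\,V(U)\le\sqrt{V(U)}/L$, the result follows.
\end{proof}

\begin{proposition}[Peak bound]\label{p:peak}
Suppose that $(\omega(t),\e(t))$ is admissible for $0\le t\le t_1$, and that $4\nu t_1\ge\e_0^2$. Then at time $t_1$,
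\[
\int(f-1)_+\,dm\le\frac{C_1}L,
\]
where $C_1$ depends on $A_1$ but not on $M$.
\end{proposition}

\begin{proof}
Let $\zeta^*(v,t)$, $v>0$, be the decreasing rearrangement of $\zeta$ with respect to $r\,dX$, and let
\[
k(v,t)=\int_0^v\zeta^*\,dv'=\max_{V(U)=v}\int_U\zeta r\,dX .
\]
For $t>0$ the function $\zeta$ is Lipschitz on $\R^3$, so $\zeta^*$ is locally Lipschitz in $v$. The function $k$ is locally Lipschitz in $t>0$, uniformly in $v$. It is nonincreasing in $t$, by \eqref{eq:cas} applied to $(\zeta-\lambda)_+$.

Write $U_\lambda=\{\zeta>\lambda\}$. By Sard's theorem, for almost every $v$ either $\zeta^*_v=0$, or $\lambda=\zeta^*(v)$ is a regular value of $\zeta$. In the second case, $U_\lambda$ realizes the maximum defining $k$. Hence the upper left time derivative of $k$ satisfies
\[
\partial_t^-k\le\int_{U_\lambda}\zeta_t\,r\,dX\le-\nu\int_{\partial U_\lambda}|\nabla\zeta|\,r\,d\mathcal H^1\le\nu P(U_\lambda)^2\zeta_v^* .
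\]
Here the advection term integrates to zero and the axis term is nonpositive. The last step uses the Cauchy--Schwarz inequality and $-1/\zeta_v^*=\int_{\partial U_\lambda}r|\nabla\zeta|^{-1}d\mathcal H^1$. In both cases Lemma \ref{l:iso} yields
\begin{equation}\label{eq:k}
\partial_t^-k\le4\pi\nu v\,\zeta^*_v+\nu\,e(U_{\zeta^*(v)})\,|\zeta_v^*| .
\end{equation}
By \eqref{eq:c2}, $\int_0^\infty e(U_\lambda)\,d\lambda\le C/L(t)\le C/L(t_1)$.

Fix $v_1>0$. Let $\varphi(\cdot,t)$ be the planar heat flow, run for the time $\rho=\nu(t_1-t)$, of the indicator of the centered disc of area $v_1$. We regard it as a function of $v=\pi|x|^2$. Then $w=-\varphi_v\ge0$ and $\varphi_t=\nu(4\pi vw)_v$. The function $N(t)=\int\zeta^*\varphi\,dv=\int kw\,dv$ satisfies, by \eqref{eq:k},
\[
N'(t)\le\nu\int e(U_{\zeta^*})|\zeta^*_v|\,w\,dv\le\frac{C\nu\|w(t)\|_\infty}{L(t_1)}\qquad\text{for a.e. }t .
\]

We claim that $\int_0^\infty\|w\|_\infty\,d\rho$ is an absolute constant. It is invariant under scaling, so we may take the unit disc. We have $w=|\nabla_x\varphi|/(2\pi|x|)$. For $\rho\ge1$ this is bounded by $C\|\nabla_x^2\varphi\|_\infty\lesssim\rho^{-2}$. For $\rho\le1$ it is bounded by $C\rho^{-1/2}$ on $\{|x|\ge1/2\}$ and by $C$ on $\{|x|\le1/2\}$. This proves the claim.

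Finally, $N(t_1)=k(v_1,t_1)$ and $N(0)\le\|\varphi(\cdot,0)\|_\infty\le v_1/(4\pi\nu t_1)$. Thus
\[
k(v_1,t_1)-\frac{v_1}{4\pi\nu t_1}\le\frac{C_1}{L(t_1)} .
\]
Since $\e(t_1)^2=4\nu t_1$, the supremum of the left-hand side over $v_1$ is $\int(f-1)_+\,dm$.
\end{proof}

\section{Dissipation of the functional}\label{s:5}

In this section all states are smooth and rapidly decaying, and gradients are taken in $y$. For a set $U$ we define
\[
J(U)=\frac14\int_Uh(f)\frac{|\nabla f|^2}f\,dm,\qquad J=J(\Pi),\qquad
\cV=J-\int S(f)\,dm-\int f^2r^2\,dm+\frac12 .
\]

\subsection{Balance law}

\begin{lemma}\label{l:balance}
Let $4\nu t\ge\e_0^2$ and $\tau=\log(4\nu t)=-2L$. As long as the solution is admissible,
\[
\frac{d\cH}{d\tau}\le-\cV+\frac C{L^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:laws}, $dD/d\tau=\int f^2r^2\,dm-1/2$. The dependence of $f$ and $m$ on $\e$ contributes $\int S(f)\,dm$ to $d\cC/d\tau$. By \eqref{eq:cas}, the evolution of $\zeta$ contributes at most $-J$. Since $dp_0/d\tau=(p_0-1)/L$, the dependence on $p_0$ contributes
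\[
\frac1{Lp_0}\Big(\frac1{p_0}-\int\phi_{p_0}(f)\,dm\Big),
\]
which is at most $C/L^2$ by \eqref{eq:c3}.
\end{proof}

\subsection{Lower bound for the dissipation}
We use the weighted Sobolev inequality
\begin{equation}\label{eq:Sob}
\int w^2r^2\,dm\lesssim\Big(\int|\nabla w|\sqrt r\,dm\Big)^2
\end{equation}
for decaying Lipschitz functions $w$. To prove it, bound $r^{3/2}|w|$ once by $\int r^{3/2}|\partial_1w|\,dy_1$ and once by $\int_{y_2}^\infty r^{3/2}|\partial_2w|\,dy_2'$. Then multiply the two bounds and integrate.

\begin{proposition}\label{p:diss}
There exists $c_1>0$ such that the following statements hold for every sequence of admissible states with $\e\to0$.

\noindent(i) If $\limsup\cV\le0$, then $\operatorname{dist}\to0$.

\noindent(ii) We have $\liminf(L\cV-c_1\cH)\ge0$.
\end{proposition}

\begin{proof}
We pass to subsequences freely. In (ii) we may assume that $L\cV\le C$, because $\cH\le A_1$. Thus $\limsup\cV\le0$ in both cases. Let $f_*=\min\{f,\lambda_*\}$ and $\lambda_1=(1+\lambda_*)/2$.

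\medskip\noindent\textit{Step 1. Convergence to the Gaussian.}
By \eqref{eq:adm}, \eqref{eq:q} and \eqref{eq:c1},
\[
\int_{\{f>\lambda_1\}}f(1+r^2)\,dm\lesssim\frac1L .
\]
We have $f^2-f_*^2\lesssim(f-\lambda_1)_+^2$, and $h\ge1/2$ on $[1,\infty)$. Hence \eqref{eq:Sob} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:spike}
\int(f^2-f_*^2)r^2\,dm\lesssim\frac{J(\{f>\lambda_1\})}L .
\end{equation}
Since $\int S(f)\,dm\le\beta$ and $\int f_*^2r^2\,dm\le\lambda_*$, it follows that $J$ is bounded.

The function $h(\lambda)/\lambda$ is bounded from below on $(0,\lambda_*)$. Thus $f_*$ is bounded in $H^1_{\rm loc}$, and it converges in $L^2_{\rm loc}$ to some $f_\infty$. By \eqref{eq:adm}, \eqref{eq:c1} and \eqref{eq:c2}, we have $f_\infty\le1$ and $N_1[f_\infty]=1$. By \eqref{eq:c2} and \eqref{eq:spike},
\[
\int S(f)\,dm\to\int_1^2\frac{N_p[f_\infty]}p\,dp,\qquad\int f^2r^2\,dm\to N_2[f_\infty].
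\]
For every fixed $\Lambda$, lower semicontinuity and Fatou's lemma give
\[
\liminf J(\{|y|<\Lambda,\ f<\lambda_1\})\ge\int_1^2\frac1{p^2}\int_{|y|<\Lambda}|\nabla f_\infty^{p/2}|^2\,dm_0\,dp .
\]
Hence $\cV_0[f_\infty]\le\liminf\cV\le0$. By Lemma \ref{l:planar}(ii), $f_\infty$ is a translate of $G$. This proves (i). It also shows that $J\to\int_1^2J_p[G]\,dp$, and therefore
\begin{equation}\label{eq:Jout}
J(\{f>\lambda_1\})\to0,\qquad\lim_{\Lambda\to\infty}\limsup J(\{|y|>\Lambda\})=0 .
\end{equation}

\medskip\noindent\textit{Step 2. The gain from vorticity outside the core.}
Let $\Lambda_0$ be large and $\Lambda_0\le\Lambda\le L^2$. We set
\[
\chi=\cos^2\Big(\frac\pi2\min\{(|y|/\Lambda-1)_+,1\}\Big),\qquad g=\chi f_*,
\]
\[
\mu=\mu(\Lambda)=1-\int g\,dm,\qquad\mu'=\int(f-g)r^2\,dm .
\]
Then $\int(f-g)\,dm\le\mu$, and $\mu\lesssim1/\log\Lambda_0+1/L$. We write $\fr$ for any quantity with the following property. For every $\kappa>0$, if $\Lambda_0$ is large enough, then far along the sequence
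\[
|\fr|\le\kappa(\mu+\mu')+\frac{C}\Lambda+o\Big(\frac1L\Big),\qquad\text{uniformly for }\Lambda_0\le\Lambda\le L^2 .
\]

We first estimate the terms outside the core. For $a\in(0,1)$ we have $f^2\le2af+4(f-a)_+^2$, and $h\ge c_a>0$ on $[a,\infty)$. Applying \eqref{eq:Sob} to $\sqrt{1-\chi}\,(f-a)_+$ and using $(1-\chi)f\le f-g$, we obtain
\[
\int(1-\chi)f^2r^2\,dm\le\big(2a+C_aJ(\{|y|>\Lambda\})\big)(\mu+\mu')+\frac C{\Lambda^2}.
\]
By \eqref{eq:Jout}, the left-hand side is of type $\fr$. Together with \eqref{eq:spike} and \eqref{eq:Jout}, this gives
\begin{equation}\label{eq:r1}
\int(f^2-g^2)r^2\,dm=\fr .
\end{equation}
Where $\chi=0$, we have $S(f)\le\beta f$ by \eqref{eq:S}. Where $\chi>0$, we have $r\simeq1$ and
\[
S(f)-S(g)\le\beta(f-g)+C(1-\chi)f^2,
\]
because $h(\lambda)\le\beta+C\lambda$ for $\lambda<\lambda_*$ and $h=1/2$ for $\lambda>\lambda_*$. Hence
\begin{equation}\label{eq:r2}
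\int(S(f)-S(g))\,dm\le\beta\mu+\fr .
\end{equation}
On the support of $\chi$ we have $r=r_c+O(\e L^2)$. Since $|\nabla\chi^{p/2}|\lesssim1/\Lambda$ and $J$ is bounded,
\begin{equation}\label{eq:r3}
J\ge r_c\int_{p_0}^2J_p[g]\,dp-\fr .
\end{equation}

We write $N_p=N_p[g]$ and $\varrho=r_c-1=O(1/L)$. By \eqref{eq:r1}--\eqref{eq:r3},
\[
\cV\ge r_c\int_{p_0}^2\Big(J_p[g]-\frac{N_p}p\Big)dp-r_c^3N_2+\frac12-\beta\mu-\fr .
\]
The definition of $\mu$ and the impulse constraint give
\[
r_cN_1=1-\mu+o(1/L),\qquad r_c^2(1-\mu)+\mu'=1+o(1/L).
\]
Therefore
\begin{equation}\label{eq:rho}
1-N_1=\mu+\varrho+\fr,\qquad2\varrho=\mu-\mu'+\fr .
\end{equation}
By Step 1, $N_2$ is arbitrarily close to $1/2$ when $\Lambda_0$ is large, so $\varrho(N_2-1/2)=\fr$. Lemma \ref{l:planar}(i) and $p_0-1=L^{-2}$ now yield
\begin{align*}
\cV&\ge(r_c-r_c^3)N_2-\frac\varrho2+(\mu+\varrho)-\beta\mu-\fr\\
&=(1-\beta)\mu-\frac\varrho2-\fr=\Big(\frac34-\beta\Big)\mu+\frac{\mu'}4-\fr .
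\end{align*}
Since $3/4-\beta=1/50$, we can fix $\Lambda_0$ so that
\begin{equation}\label{eq:gain}
\frac{\mu+\mu'}{100}\le\cV+\frac C\Lambda+o\Big(\frac1L\Big),\qquad\Lambda_0\le\Lambda\le L^2 .
\end{equation}

\medskip\noindent\textit{Step 3. Upper bound for $\cH$.}
We now use $L\cV\le C$. By \eqref{eq:gain}, the circulation outside $\{|y|\le2\Lambda\}$ is at most $\mu(\Lambda)\lesssim1/L+1/\Lambda$. From here on, $g$, $\mu$ and $\mu'$ correspond to $\Lambda=L^2$. Integrating the preceding bound against $d\Lambda/\Lambda$, we get
\[
\int_{|y|>2\Lambda_1}g\log|y|\,dm_0\lesssim\frac{\log\Lambda_1}{\Lambda_1}+\frac{\log L}L\qquad(\Lambda_1\ge\Lambda_0).
\]
As $g$ is bounded and converges to $f_\infty$ in $L^1$, it follows that $\Elog[g]\to\Elog[G]$. The kernel $\cG$ is positive and $f\ge g$. Hence \eqref{eq:F} gives
\[
2E\ge r_c(1-\mu)^2(L+\log8-2)+\Elog[G]+o(1).
\]
By \eqref{eq:rho}, $D\le CL(\mu+\mu')+o(1)$ with an absolute constant $C$.

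By convexity, $\Phi(f)\le\Phi(g)+\Phi'(f)(f-g)$. Since $f\le C_0/\e$, we have $\Phi'(f)\le CL$. Thus
\[
\cC\le CL\mu+\int_{p_0}^2\Big(\int g^p\,dm-\frac1p\Big)\frac{dp}{p(p-1)} .
\]
Because $\int g^p\,dm\le\lambda_*^{p-1}$, the last integrand is bounded from above, uniformly in $p$. It tends to zero for each $p$. By Fatou's lemma, $\cC\le CL\mu+o(1)$.

Combining these bounds with \eqref{eq:gain} for $\Lambda=L^2$, we obtain $\cH\le CL\cV+o(1)$ with an absolute constant $C$. This proves (ii).
\end{proof}

\section{Core profile and Kelvin--Hicks formula}\label{s:6}

We first propagate admissibility and show that $\cH$ decays. We then express the speed through the energy.

\subsection{Decay of the functional}
Let $L_0=\log(1/\e_0)$ and $t_0=\e_0^2/(4\nu)$.

\begin{proposition}\label{p:decay}
Let $A_1=A+3$ and $M=2C_1+1$, with $C_1$ as in Proposition \ref{p:peak}. If $\e_*$ is small in terms of $A$, then $(\omega(t),\e(t))$ is admissible on $[0,T_*]$. Moreover, for every $\eta_1>0$ there exists $L_1=L_1(A,\eta_1)$ such that
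\begin{equation}\label{eq:decay}
\cH(t)\le\eta_1+(A+2)\Big(\frac L{L_0}\Big)^{2c_1}\qquad\text{whenever }L(t)\ge L_1 .
\end{equation}
\end{proposition}

\begin{proof}
On $[0,t_0]$ we have $f\le1$ by \eqref{eq:Nash}, and hence $\cC\le1/2$. By \eqref{eq:laws}, the quantity $2E$ decreases on this interval by at most $4\pi\nu t_0\|\zeta_0\|_\infty\le1$. Since $\log8-2+\Elog[G]<1/2$, we have $\cH\le A+2$ on $[0,t_0]$.

Let $t\ge t_0$, and suppose that the solution is admissible up to time $t$. By Proposition \ref{p:diss}(ii), if $L\ge L_1(A,\eta_1)$, then $L\cV\ge c_1(\cH-\eta_1/2)$. Increasing $L_1$, we deduce from Lemma \ref{l:balance} that
\[
\frac{d\cH}{d\tau}\le-\frac{c_1}L(\cH-\eta_1).
\]
Since $dL/d\tau=-1/2$, the function $(\cH-\eta_1)L^{-2c_1}$ is nonincreasing. This gives \eqref{eq:decay}.

We take $\eta_1=1/2$ and choose $\e_*$ accordingly. Then $\cH\le A_1-1/2$ at time $t$. By Proposition \ref{p:peak}, $\int(f-1)_+\,dm\le M/(2L)$. Both quantities are continuous in time, so admissibility persists until $T_*$.
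\end{proof}

\subsection{The speed}
We define $\vartheta=\vartheta(X,Y)$ by $\sin^2\vartheta=(r-r')^2/|X-Y|^2$.

\begin{proposition}\label{p:speed}
There exists $Z\in C[0,T_*]\cap C^1(0,T_*]$ such that $|Z-z_c|\lesssim\delta$ and
\begin{equation}\label{eq:speed}
\Big|4\pi\dot Z-2E-\iint(1+\sin^2\vartheta)\,\omega(X)\omega(Y)\,dX\,dY\Big|\lesssim L\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Theta(z,r)$ be smooth, equal to $z$ within distance $1/4$ of $(0,1)$, and supported within distance $1/2$ of that point. Set $I(Z,t)=\int\Theta(z-Z,r)\omega\,dX$. By \eqref{eq:c1}, $I(z_c,t)=O(\delta)$, and $\partial_ZI=-1+O(\delta)$ for $|Z-z_c|\le1/8$. Thus $I(\cdot,t)$ has a unique zero $Z(t)$ in this interval, and $|Z-z_c|\lesssim\delta$. By \eqref{eq:c2} and the continuity of $\omega$ in $L^1$, the centers at nearby times are within $2\sqrt{\e_*}$ of each other. Hence $Z$ is continuous, and it is $C^1$ for $t>0$ by the implicit function theorem.

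We now write $\Theta$ for $\Theta(z-Z,r)$. Differentiating $I(Z(t),t)=0$ and using \eqref{eq:NS}, we get
\[
\dot Z\int\Theta_z\,\omega\,dX=\iint H(X,Y)\omega(X)\omega(Y)\,dX\,dY+\nu\int\Big(\Delta\Theta-\frac{\Theta_r}r\Big)\omega\,dX,
\]
where $2H=\nabla\Theta(X)\cdot K(X,Y)+\nabla\Theta(Y)\cdot K(Y,X)$. We have $\int\Theta_z\omega=1+O(\delta)$, and the last term is $O(\nu\delta)$.

By \eqref{eq:F}, $K(X,Y)+K(Y,X)=O(1+|\log|X-Y||)$ for nearby points in the region $1/4\le r\le2$. Together with $|K|\lesssim|X-Y|^{-1}$, this gives $|H|\lesssim1+\cG$ on $\Pi\times\Pi$. If both points lie within distance $1/4$ of $(Z,1)$, a direct computation with $s=d^2$ gives
\[
4\pi H=\sqrt{rr'}\Big[\Big(\frac{F(s)}2-sF'(s)\Big)\Big(\frac1{r^2}+\frac1{r'^2}\Big)-\frac{2sF'(s)\sin^2\vartheta}{rr'}\Big].
\]
Let $\rho(X)=\min\{|X-(Z,1)|,1\}$. By \eqref{eq:F}, for all $X,Y\in\Pi$,
\[
|4\pi H-\cG-1-\sin^2\vartheta|\lesssim(\rho(X)+\rho(Y))(1+\cG).
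\]
By \eqref{eq:psi}, the right-hand side integrates against $\omega(X)\omega(Y)$ to $O(L\delta)$. Since $E\lesssim L$ and $\nu\le1$, we obtain \eqref{eq:speed}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t:1}]
By Proposition \ref{p:decay}, Proposition \ref{p:conc} applies on $[0,T_*]$. The estimate \eqref{eq:t1a} is contained in \eqref{eq:c2}. By \eqref{eq:c1}, $\delta\lesssim1/L$ and $2E=L+O(1)$. Hence \eqref{eq:t1b} follows from Proposition \ref{p:speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
If (i) fails for every $\theta$, there is a sequence of viscosities, data and times with $L\to\infty$ and $L/L_0\to0$ along which one of its two inequalities fails. By \eqref{eq:decay}, $\limsup\cH\le0$. Proposition \ref{p:small} then gives $\operatorname{dist}\to0$, $D\to0$ and $L\delta\to0$. The average of $\sin^2\vartheta$ over pairs of points of a radial density is $1/2$. Thus \eqref{eq:speed} yields
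\[
4\pi\dot Z=L+\log8-2+\Elog[G]+\frac32+o(1)=\log\frac8\e-\frac{1+\log2-\gamma_E}2+o(1).
\]
The right-hand side is $4\pi W_S+o(1)$, which is a contradiction. So (i) holds for some $\theta_1$, and hence for every $\theta\le\theta_1$.

We turn to (ii). By (i), the set $\mathcal B$ lies in the time interval $\mathcal I$ on which $t\ge t_0$, $\e\le\theta$ and $L\ge\theta_1L_0$. Let $\theta$ be small. Proposition \ref{p:diss}(i) gives $\cV\ge c(A,\eta)>0$ on $\mathcal B$. Proposition \ref{p:diss}(ii) and \eqref{eq:c1} give $\cV\ge-C/L$ on $\mathcal I$. By Lemma \ref{l:balance} and \eqref{eq:c1}, $\int_{\mathcal I}\cV\,d\tau\le C$. Since $d\tau=dt/t$,
\[
c(A,\eta)\int_{\mathcal B}\frac{dt}t\le C+C\int_{\mathcal I}\frac{d\tau}L\le C+2C\log\frac1{\theta_1}.
\]
Decreasing $\theta$ once more proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:3}]
Fix $\kappa\in(0,1)$. On $[\kappa t,t]$, Theorem \ref{t:2}(i) gives $\dot Z-W_S=o(1)$ uniformly. By \eqref{eq:t1b}, the integral of $|\dot Z-W_S|$ over $[0,\kappa t]$ is at most $C(\kappa t+t_0)$, and $t_0=o(t)$. Letting $\kappa\to0$, we find $Z(t)-Z(0)=\int_0^tW_S\,dt'+o(t)$. Integrating \eqref{eq:Saffman} gives the stated formula.
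\end{proof}

\end{document}
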